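\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Rh}{\widehat{\mathbf{R}}{}^n}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\title{Continuity and smoothness of optimal maps\\ for the Coulomb cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two probability densities on $\R^n$ are to be coupled so as to minimize the expected repulsion $|x-y|^{-s}$. For $s=1$ this problem describes a pair of strictly correlated electrons, and its optimal map was known to be regular outside an unspecified closed null set. We determine this set. If $0<s\le2$, and the densities are locally bounded above and below and have finite moments of order $n-1$, then exactly one point is singular, and it is sent to infinity. The map extends to a homeomorphism of the sphere $\R^n\cup\{\infty\}$. Away from the singular point it is locally H\"older continuous, and smooth if the densities are. Without the moment condition, the point is replaced by a compact convex set whose dimension is bounded by the decay of the target. Both thresholds are sharp: every dimension permitted by this bound occurs, and for each $s>2$ there are smooth positive densities whose optimal map jumps on a set of positive $(n-1)$-dimensional measure. The proof uses cost-exponential coordinates, which we show make the potentials globally level-set convex, in the sense of Figalli, Kim and McCann and of Liu, across both the diagonal and the point at infinity.
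\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\mu^\pm=f^\pm dx$ be probability measures on $\R^n$, $n\ge2$, and for $s>0$ let
\begin{equation}\label{cost}
c(x,y)=\frac1{s|x-y|^{s}}.
\end{equation}
Monge's problem for this repulsive cost asks for a map $G$ attaining
\begin{equation}\label{Monge}
\inf_{G_\#\mu^+=\mu^-}\int_{\R^n}c(x,G(x))\,d\mu^+(x).
\end{equation}
When $n=3$, $s=1$ and $f^+=f^-$, this is the strong-interaction limit of density functional theory for two electrons. It was proposed by Seidl \cite{Seidl}, and identified as a transport problem by Buttazzo, De Pascale and Gori-Giorgi \cite{BDG} and by Cotar, Friesecke and Kl\"uppelberg \cite{CFK}; see \cite{FGG} for a survey. The map $G$ gives the position of one electron in terms of the other, and is called the co-motion function.

Existence and uniqueness of $G$ were proved in \cite{CFK}, where it was also computed for radial densities. Its regularity is the next question. It matters in applications because corrections to the strong-interaction limit involve the Hessian of the Kantorovich potential; see Colombo, Di Marino and Stra \cite{CDS}. The best result for general densities is due to Friesecke and Ried \cite{FR}. They showed that, for $s=1$ and bounded, strictly positive, $\alpha$-H\"older marginals, $G$ is a $C^{1,\alpha}$ diffeomorphism outside a closed set of measure zero. This is the Coulomb counterpart of the partial regularity theorem of De Philippis and Figalli \cite{DF}. It leaves open how large the singular set is, and in particular whether $G$ can jump across a hypersurface. For the quadratic cost such jumps occur when the target is not convex \cite{Caffarelli}, and the bound $n-1$ on the dimension of the singular set was obtained only recently \cite{CLLLW}.

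We show that, for positive densities on $\R^n$, the Coulomb map never jumps. Under a moment condition, its singular set is a single point. The same holds for $0<s\le2$, and for no larger $s$; see Theorems \ref{T:main} and \ref{T:sharp}.

Full regularity for non-quadratic costs is governed by the curvature condition of Ma, Trudinger and Wang \cite{MTW}. Its weak form {\bf (A3)}$_{\bf w}$ was introduced by Trudinger and Wang \cite{TW}, who also examined it for power costs, and was shown to be necessary by Loeper \cite{Loeper}. The cost \eqref{cost} satisfies it off the diagonal when $s\le2$. Nevertheless, as noted in \cite{FR}, the theorems built on this condition do not apply to \eqref{Monge}. They require a smooth cost and a $c$-convex target on which the density is bounded below. Here the cost is infinite on the diagonal, the density decays, and the target, seen from any point in cost-exponential coordinates, is the non-convex set $\R^n\setminus\{0\}$. For the cost $-\log|x-y|$, stereographic projection fills this hole smoothly and leads to the reflector antenna problem \cite{Loepersphere}. For $s>0$ the curvature blows up at the missing point, and Theorem \ref{T:sharp}(b) shows that a whole disc can be sent there.

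It is an observation of Figalli, Kim and McCann \cite{FKM}, made independently by Liu \cite{Liu}, that under {\bf (A3)}$_{\bf w}$ a potential acquires convex sublevel sets once a null Lagrangian is added to it and cost-exponential coordinates are chosen. Unlike the curvature, this property makes sense where the cost is singular. We prove that it holds on all of $\R^n$, provided the origin is interpreted as a particle at infinity (Theorem \ref{T:convex}). The proof adapts an argument of Kim and McCann \cite{KM}. Three consequences follow. First, every contact set is connected, so Loeper's volume comparison \cite{Loeper} can be carried out on a short arc far from all singularities. This yields continuity and injectivity, after which the interior theory of \cite{FKM,Liu,LTW} can be applied on small balls. Second, the points sent to infinity form a convex set, and a flat piece of this set forces the target to have a heavy tail (Theorem \ref{T:dimension}). A convex exceptional set arises in a similar way in Figalli's work \cite{Figalli} on quadratic transport to a density with one singular point. Third, the volume comparison along segments ending at infinity gives the rate at which $G$ diverges (Theorem \ref{T:rate}).

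Only the two-marginal problem is treated here. We make no claim about three or more electrons.

\section{Main results}

We write $\Rh=\R^n\cup\{\infty\}$ for the one-point compactification, and use the following hypotheses:

\medskip
\noindent{\bf (H0)} $f^\pm$ are probability densities vanishing outside open sets $\Omega^\pm\subset\R^n$;\\
{\bf (H1)} $f^\pm\in L^n_{loc}(\Omega^\pm)$ and $1/f^\pm\in L^\infty_{loc}(\Omega^\pm)$;\\
{\bf (H2)} $\Omega^+=\Omega^-=\R^n$;\\
{\bf (H3)} $\int|x|^{n-1}f^\pm(x)\,dx<\infty$.
\medskip

\noindent Any two continuous positive probability densities on $\R^n$ satisfy {\bf (H0)}--{\bf (H2)}.

\begin{theorem}[Regularity of optimal maps for repulsive costs]\label{T:main}
Let $n\ge2$ and $0<s\le2$, and assume {\bf (H0)}--{\bf (H2)}.
\begin{enumerate}
\item[(a)] The minimizer of \eqref{Monge} has a continuous representative $G:\R^n\to\Rh$, and its potential belongs to $C^1(\R^n)$. There are non-empty compact convex sets $K^\pm$ with empty interior such that $K^+=G^{-1}(\infty)$ and $G$ is a homeomorphism of $\R^n\setminus K^+$ onto $\R^n\setminus K^-$.
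\item[(b)] If {\bf (H3)} holds, then $K^\pm=\{x^\pm\}$ are single points. Setting $G(\infty)=x^-$ makes $G$ a homeomorphism of $\Rh$.
\item[(c)] If $f^\pm$ are locally bounded, then $G$ and $G^{-1}$ are locally H\"older continuous outside $K^+$ and $K^-$ respectively, with exponent $1/(2n-1)$ when $s<2$. If $f^\pm\in C^{k,\alpha}_{loc}$, with $k\ge0$ and $0<\alpha<1$, then $G:\R^n\setminus K^+\to\R^n\setminus K^-$ is a $C^{k+1,\alpha}_{loc}$ diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u,v$ be the potentials of Lemma \ref{L:potentials}, and let $K^+,K^-$ be the sets where they attain their minima. These are non-empty and compact by \eqref{gap}, and convex by Theorem \ref{T:convex}(c). By \eqref{K}, $x\in K^+$ exactly when the contact set $\p^cu(x)$ contains $\infty$. Proposition \ref{P:single} shows that a contact set containing a finite point contains nothing else. Thus $\p^cu(x)=\{G(x)\}$ is a singleton for every $x$. The map $G$ is continuous because its graph is closed and $\Rh$ is compact, and $u\in C^1$ by Corollary \ref{C:local}. The same applies to $v$. The singular sets $\Sigma^\pm$ of Theorem \ref{T:open} therefore coincide with $K^\pm$, and that theorem gives the rest of (a), as well as (c).

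Under {\bf (H3)}, Theorem \ref{T:dimension} with $k=1$ shows that $K^+$ is a point, and by symmetry so is $K^-$. The extension of $G$ is then a bijection of $\Rh$. It is continuous at $\infty$ by \eqref{escape}, hence a homeomorphism.
\end{proof}

Since $K^+$ is never empty, the singular set in (b) is as small as it can be. The hypotheses on $s$ and on the moments cannot be improved either, as we prove in Section \ref{S:examples}:

\begin{theorem}[Sharpness of both thresholds]\label{T:sharp}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] For each $s>2$ there is a smooth positive density $f^+=f^-$ on $\R^n$, with Gaussian decay, and a ball in which the optimal map is bounded but has non-removable discontinuities on a set of positive $(n-1)$-dimensional Hausdorff measure.
\item[(b)] For each $0<s\le2$ and $1\le k\le n-1$ there are continuous positive densities on $\R^n$ such that $K^+$ is a $k$-dimensional ball, $f^+$ has a finite moment of order $n-1$, and $\mu^-(\{|y|\ge R\})=O(R^{k-n})$ as $R\to\infty$.
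\end{enumerate}
\end{theorem}

For the Newtonian kernel $|x-y|^{2-n}$, $n\ge3$, Theorem \ref{T:main} thus holds precisely in dimensions three and four. Taking $k=1$ in (b) shows that no moment of order less than $n-1$ can replace {\bf (H3)}. In the physical case we obtain the following description.

\begin{corollary}[Two strictly correlated electrons]\label{C:electrons}
Let $n=3$, $s=1$ and $f^\pm=\rho$, where $\sqrt\rho\in H^1(\R^3)$, $1/\rho\in L^\infty_{loc}(\R^3)$ and $\int|x|^2\rho<\infty$. Then $G$ is a continuous involution of $\R^3\cup\{\infty\}$, which exchanges $\infty$ with a point $x_*$. The Kantorovich potential $W=u(\infty)-u$ is $C^1$, has convex superlevel sets, has $x_*$ as its only critical point, and satisfies
\[
W(x)=|x-x_*|^{-1}+o(|x|^{-2})\qquad\text{as }x\to\infty.
\]
If moreover $C^{-1}e^{-C|x|}\le\rho(x)\le Ce^{-|x|/C}$ for some $C$, then $\sup_{B_\e(x_*)}|DW|$ is comparable to $|\log\e|^{-2}$ as $\e\to0$.
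\end{corollary}

\begin{proof}
Sobolev's inequality gives $\rho\in L^3$, so Theorem \ref{T:main}(b) applies. Since $c$ is symmetric, $G^{-1}$ is also optimal, and uniqueness gives $G^{-1}=G$. The level sets are convex by Theorem \ref{T:convex}(c). By \eqref{map},
\[
DW(x)=-\frac{x-G(x)}{|x-G(x)|^3},
\]
which vanishes only at $x_*$. As $x\to\infty$ we have $G(x)\to x_*$, so $DW=D|x-x_*|^{-1}+o(|x|^{-3})$. Integration along rays gives the expansion of $W$.

For the last claim let $R=\min\{|G(x)|:|x-x_*|\le\e\}$. Theorem \ref{T:rate} gives $R\ge C^{-1}|\log\e|$. Conversely, $C^{-1}\e^3\le\mu^+(B_\e(x_*))\le\mu^-(\{|y|\ge R\})\le Ce^{-R/C}$ gives $R\le C|\log\e|$.
\end{proof}

Without {\bf (H2)} there are other singularities. For the uniform density on a ball, the radial formula of \cite{CFK} spreads the centre over the whole boundary. Theorem \ref{T:open} shows that this is the only other mechanism: for arbitrary open sets $\Omega^\pm$, a point can be singular only if its neighbours are sent towards $\p\Omega^-\cup\{\infty\}$.

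\section{Background and notation}

The letter $C$ denotes positive constants which may change from line to line, and $B_r=B_r(0)$. We set $c(x,x)=+\infty$ and $c(x,\infty)=c(\infty,x)=0$ for $x\in\R^n$. Then $c:\R^n\times\Rh\to[0,+\infty]$ is continuous. Put
\[
a=\frac{s+2}{s+1}\in(1,2).
\]
The \emph{cost-exponential coordinate} of $y$ seen from $x$, and its inverse, are
\[
P_x(y)=-D_xc(x,y)=\frac{x-y}{|x-y|^{s+2}},\qquad Y_x(p)=x-|p|^{-a}p .
\]
Thus $P_x(y)$ is the force which a particle at $y$ exerts at $x$. With $P_x(\infty)=0$ and $Y_x(0)=\infty$, the map $P_x$ is a homeomorphism of $\Rh\setminus\{x\}$ onto all of $\R^n$. We also need
\begin{equation}\label{A}
A(p)=-D^2_{xx}c(x,Y_x(p))=|p|^aI-(s+2)|p|^{a-2}p\otimes p,\qquad A(0)=0.
\end{equation}
By symmetry, $-D_yc(x,y)=P_y(x)$ and $-D^2_{yy}c(x,y)=A(P_y(x))$. Condition {\bf (A3)}$_{\bf w}$ asks that $\p_\eta^2A(p)[\xi,\xi]\ge0$ for all orthonormal $\xi,\eta$, and {\bf (A3)} asks for strict inequality.

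A \emph{plan} is a probability measure $\gamma$ on $\R^n\times\R^n$ with marginals $\mu^\pm$. It is \emph{optimal} if it minimizes $\int c\,d\gamma$. The next lemma uses the truncation argument of Buttazzo, Champion and De Pascale \cite{BCD}. We include the proof since we need unequal marginals and uniform bounds.

\begin{lemma}[Bounded semiconvex potentials]\label{L:potentials}
Let $s,\beta>0$, and let $\mu^\pm$ be probability measures giving mass at most $1/3$ to each ball of radius $\beta$. Then an optimal plan exists, and there are functions $u,v$ on $\R^n$ with
\begin{equation}\label{dual}
u(x)=\sup_{y\in\R^n}\{-c(x,y)-v(y)\},\qquad v(y)=\sup_{x\in\R^n}\{-c(x,y)-u(x)\},
\end{equation}
such that $u(x)+v(y)+c(x,y)=0$ on the support of every optimal plan. They are bounded, Lipschitz and semiconvex, with constants depending only on $s$ and $\beta$.
\end{lemma}

\begin{proof}
Let $L=3\beta^{-s}/s$ and $c_L=\min\{c,L\}$. Kantorovich duality for bounded continuous costs \cite[Theorem 5.10]{Villani} provides a plan $\gamma$, and functions $u_0,v_0$ satisfying \eqref{dual} for $c_L$, with $u_0+v_0+c_L=0$ on $\spt\gamma$. Their oscillations are at most $L$. Normalizing $\inf v_0=0$, we have $0\le v_0\le L$ and $-L\le u_0\le0$.

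Let $(x,y)\in\spt\gamma$. The sets $B_\beta(y)\times\R^n$ and $\R^n\times B_\beta(x)$ have total mass at most $2/3$, so some $(x',y')\in\spt\gamma$ lies outside both. Then
\[
c_L(x,y)+c_L(x',y')\le c_L(x,y')+c_L(x',y)\le2L/3 .
\]
Hence $c_L=c$ on $\spt\gamma$.

Define $v(y)=\sup_x\{-c(x,y)-u_0(x)\}$, and define $u$ by the first formula in \eqref{dual}. Then $v\le v_0$ and $u\le u_0$, and the second formula follows. Letting the variable in each supremum tend to infinity gives $v\ge0$ and $u\ge-L$. On $\spt\gamma$ we have $0\le u+v+c\le u_0+v_0+c_L=0$. So $\gamma$ is optimal for $c$, and $u+v+c$ vanishes on the support of every optimal plan.

Pairs with $c\ge2L$ do not contribute to \eqref{dual}. We may therefore replace $c$ there by a smooth function of $x-y$ which equals $c$ where $c\le2L$ and is at least $2L$ elsewhere. Such a function has bounded first and second derivatives, which gives the remaining claims.
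\end{proof}

The lemma applies to any absolutely continuous $\mu^\pm$. By \eqref{dual}, the potentials extend continuously to $\Rh$, with $u(\infty)=-\inf v$ and $v(\infty)=-\inf u$. Since $u+v=-c<0$ on the support of an optimal plan, $\inf u+\inf v<0$. Therefore
\begin{equation}\label{gap}
u(\infty)>\inf u,\qquad v(\infty)>\inf v,\qquad u(\infty)+v(\infty)>0 .
\end{equation}
The \emph{contact set} of $x\in\R^n$ is
\[
\p^cu(x)=\{y\in\Rh\mid u(x)+v(y)+c(x,y)=0\},
\]
and $\p^cv(y)$ is defined symmetrically. Contact sets are non-empty because $\Rh$ is compact, and their graph is closed in $\R^n\times\Rh$. We have $y\in\p^cu(x)$ if and only if $x$ minimizes $u+c(\cdot,y)$. In particular,
\begin{equation}\label{K}
K^+:=\operatorname{argmin}u=\{x\mid\infty\in\p^cu(x)\},
\end{equation}
and similarly for $K^-:=\operatorname{argmin}v$. Moreover,
\begin{equation}\label{escape}
x_j\to\infty,\quad y_j\in\p^cu(x_j)\qquad\Longrightarrow\qquad\dist(y_j,K^-)\to0 .
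\end{equation}
Indeed $v(y_j)\le-u(x_j)\to\inf v$, and $v(\infty)>\inf v$.

Let $\p u$ denote the ordinary subdifferential of the semiconvex function $u$. Clearly $P_x(\p^cu(x))\subset\p u(x)$. So wherever $u$ is differentiable, its contact set is the single point
\begin{equation}\label{map}
G(x)=Y_x(Du(x)).
\end{equation}
For absolutely continuous marginals, the optimal plan is therefore unique and is induced by $G$. Likewise $\p^cv(y)$ is a singleton for almost every $y$. Hence, for Borel sets $X,Z\subset\R^n$,
\begin{equation}\label{mass}
Z\subset\p^cu(X)\qquad\Longrightarrow\qquad\mu^-(Z)\le\mu^+(X).
\end{equation}

Finally we recall the interior theory for smooth costs, in the special case that we need. A smooth bounded convex set is \emph{strongly convex} if its principal curvatures are positive.

\begin{theorem}[Interior regularity away from the singularities of the cost]\label{T:known}
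Let $U,V\subset\R^n$ be balls with disjoint closures, such that $P_y(U)$ and $P_x(V)$ are strongly convex for all $(x,y)\in\overline U\times\overline V$. Assume $c$ satisfies {\bf (A3)}$_{\bf w}$. Let $G$ be the optimal map between two probability densities which lie between positive constants on an open set $U'\subset U$ and on $V$ respectively, and vanish elsewhere. Then:
\begin{enumerate}
\item[(i)] $G$ is locally H\"older continuous in $U'$;
\item[(ii)] the exponent may be taken to be $1/(2n-1)$ if {\bf (A3)} holds;
\item[(iii)] $G\in C^{k+1,\alpha}_{loc}(U')$ if the densities are $C^{k,\alpha}_{loc}$ in $U'$ and $V$, with $k\ge0$ and $0<\alpha<1$.
\end{enumerate}
\end{theorem}

Part (i) is \cite[Theorem 2.1]{FKM}, and (ii) is due to Liu \cite{Liu}. Part (iii) is the $C^{2,\alpha}$ estimate of Liu, Trudinger and Wang \cite{LTW}, followed by Schauder theory. For its validity under {\bf (A3)}$_{\bf w}$, which we need only when $s=2$, see \cite[Remark 4.1]{LTW} and \cite[Section 2]{FKM}.

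\section{Level-set convexity across the diagonal and infinity}

We begin with the curvature. The computation for power costs goes back to \cite{TW}. We repeat it because the case of equality will matter.

\begin{lemma}[Strict convexity transverse to a line]\label{L:curvature}
Let $0<s\le2$, $p\in\R^n$, and let $\xi\perp\eta$ be non-zero. Then $t\mapsto A(p+t\eta)[\xi,\xi]$ is strictly convex on $\R$. Condition {\bf (A3)} holds on $\R^n\setminus\{0\}$ if $s<2$, and {\bf (A3)}$_{\bf w}$ holds if $s=2$. If $s>2$, then {\bf (A3)}$_{\bf w}$ fails.
\end{lemma}

\begin{proof}
Take $|\xi|=|\eta|=1$ and $p\ne0$. Set $\sigma=(p\cdot\eta)^2/|p|^2$ and $\tau=(p\cdot\xi)^2/|p|^2\in[0,1-\sigma]$. We have $\p_\eta^2|p|^b=b|p|^{b-2}(1+(b-2)\sigma)$, and $p\cdot\xi$ is constant in the direction $\eta$. So \eqref{A} gives $\p_\eta^2A(p)[\xi,\xi]=a|p|^{a-2}Q(\sigma,\tau)$, where
\[
Q(\sigma,\tau)=1-\frac{s}{s+1}\sigma+s\tau\Big(1-\frac{3s+2}{s+1}\sigma\Big).
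\]
This is affine in $\tau$. At the two ends of its range, $Q(\sigma,0)\ge1/(s+1)$ and
\[
Q(\sigma,1-\sigma)=\frac{s(3s+2)}{s+1}\Big(\sigma-\frac{2s+2}{3s+2}\Big)^2+\frac{(s+1)(2-s)}{3s+2}.
\]
Thus $Q>0$ if $s<2$. If $s=2$, then $Q\ge0$, with equality only if $\sigma=3/4$. If $s>2$, then $Q<0$ for a suitable $p$ in the plane of $\xi$ and $\eta$.

On a line in the direction $\eta$ which misses the origin, $\sigma=3/4$ at only two points. This gives strict convexity for $s\le2$. On a line through the origin, $A(p)[\xi,\xi]=|p|^a$, which is strictly convex since $a>1$.
\end{proof}

Part (a) of the next theorem is Loeper's maximum principle \cite{Loeper}, and part (b) is the level-set convexity of \cite{FKM,Liu}. What we add is that both hold on the whole coordinate space $\R^n$, where a segment may run through infinity or through a pole of the cost.

\begin{theorem}[Modified potentials are globally level-set convex]\label{T:convex}
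Let $0<s\le2$, and let $u,v$ be as in Lemma \ref{L:potentials}.
\begin{enumerate}
\item[(a)] For $x,x'\in\R^n$, the function $p\in\R^n\mapsto c(x,Y_x(p))-c(x',Y_x(p))\in[-\infty,\infty)$ has convex sublevel sets.
\item[(b)] For $x\in\R^n$, so does the modified potential
\[
\tilde v_x(p)=v(Y_x(p))+c(x,Y_x(p))+u(x).
\]
\item[(c)] The functions $u$ and $v$ themselves have convex sublevel sets in $\R^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $p_t=(1-t)p_0+tp_1$, $y_t=Y_x(p_t)$ and $g(t)=c(x,y_t)-c(x',y_t)$. Suppose that $g(t)>\max\{g(0),g(1)\}$ for some $t\in(0,1)$. Then $p_0\ne p_1$ and $x'\ne x$, and the inequality persists under small changes of $p_0,p_1,x'$. As $n\ge2$, we may assume that the line $\{p_t\mid t\in\R\}$ misses the origin. Let $t_*\in\R$ be the unique critical point of $|p_t|$. Moving $x'$, we may also assume that it lies neither on the arc $\{y_t\mid0\le t\le1\}$ nor on the straight line through $x$ and $y_{t_*}$.

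Now $g$ is smooth on $[0,1]$ and has an interior maximum point $t_0$. Write $\bar y=y_{t_0}$ and $\zeta=\dot y_{t_0}\ne0$, and set
\[
q_\vartheta=(1-\vartheta)P_{\bar y}(x)+\vartheta P_{\bar y}(x'),\qquad0\le\vartheta\le1 .
\]
Then $q_1\ne q_0$ and $(q_1-q_0)\cdot\zeta=g'(t_0)=0$.

We claim that $q_\vartheta$ never vanishes. Otherwise $q_1$ is a negative multiple of $q_0$, so $x,\bar y,x'$ are collinear and $q_0\cdot\zeta=0$. The last equality says that $t_0$ is a critical point of $|y_t-x|=|p_t|^{-1/(s+1)}$. Thus $t_0=t_*$, contrary to the choice of $x'$.

Hence $x_\vartheta=Y_{\bar y}(q_\vartheta)$ is a smooth path from $x$ to $x'$ in $\R^n\setminus\{\bar y\}$. Following \cite{KM}, consider
\[
h(\vartheta)=\p_t^2\big|_{t=t_0}\big(c(x,y_t)-c(x_\vartheta,y_t)\big)
=\big(A(q_\vartheta)-A(q_0)\big)[\zeta,\zeta]+(q_\vartheta-q_0)\cdot\ddot y_{t_0}.
\]
By Lemma \ref{L:curvature}, $h$ is strictly convex. Also $h(0)=0$, and $h'(0)=\p_t^2(p_t\cdot\dot x_0)=0$. Therefore $g''(t_0)=h(1)>0$, which is impossible at a maximum.

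(b) The second formula in \eqref{dual} also holds at $y=\infty$. So $\tilde v_x$ is the supremum over $x'$ of the functions in (a), each shifted by the constant $u(x)-u(x')$.

(c) Each sublevel set of $-c(\cdot,y)$ is a ball or all of $\R^n$. By \eqref{dual}, the sublevel sets of $u$ and $v$ are intersections of such sets.
\end{proof}

\begin{corollary}[Every subgradient comes from a contact point]\label{C:local}
Let $0<s\le2$. Then $\p u(x)=P_x(\p^cu(x))$ for all $x\in\R^n$. In particular, if $x\ne y$ is a local minimum point of $u+c(\cdot,y)$, then $y\in\p^cu(x)$.
\end{corollary}

\begin{proof}
The set $P_x(\p^cu(x))=\{\tilde v_x\le0\}$ is convex. By \eqref{map} and the closedness of the contact relation, it contains every limit of gradients $Du(x_j)$ with $x_j\to x$. Since $u$ is semiconvex, the convex hull of these limits is $\p u(x)$ \cite[Theorem 25.6]{Rockafellar}. The opposite inclusion was noted before \eqref{map}. At a local minimum point of $u+c(\cdot,y)$ we have $P_x(y)\in\p u(x)$, and the last claim follows because $P_x$ is injective.
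\end{proof}

\section{A contact set which meets the target is a single point}

In this section and the next, $0<s\le2$. Two supporting functions which cross at $x_0$ create a ridge in the graph of $u$. Loeper \cite{Loeper} observed that positive curvature then forces a whole tube in the target to be supplied from a small ball around $x_0$. Strict convexity in Lemma \ref{L:curvature} is enough for his argument. This lets us include the degenerate exponent $s=2$, and supporting functions whose pole is at infinity.

\begin{lemma}[A ridge attracts a tube]\label{L:ridge}
Let $p_0\ne p_1$, and suppose that $p_t=(1-t)p_0+tp_1$ does not vanish for $t\in[\frac14,\frac34]$. There are $\delta,r_0,\theta>0$, depending only on $s,p_0,p_1$, with the following property. Given $x_0\in\R^n$, set
\[
y_t=Y_{x_0}(p_t),\qquad M_t(h)=c(x_0,y_t)-c(x_0+h,y_t).
\]
Suppose that $0<r\le r_0$, $0\le\kappa<\delta r^2$, and
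\begin{equation}\label{ridge}
u(x_0+h)\ge u(x_0)-\kappa+\max\{M_0(h),M_1(h)\}\qquad\text{for }|h|\le r.
\end{equation}
Then the $\theta r$-neighbourhood of the arc $\{y_t\mid\frac14\le t\le\frac34\}$ lies in $\p^cu(B_r(x_0))$.

If $p_0,p_1$ are rotated and multiplied by $R^{-s-1}$, the constants $(\delta,r_0,\theta)$ may be replaced by $(R^{-s-2}\delta,Rr_0,\theta)$.
\end{lemma}

\begin{proof}
Let $\eta=p_1-p_0$. Uniformly for $t\in\{0,1\}\cup[\frac14,\frac34]$,
\[
M_t(h)=p_t\cdot h+\tfrac12A(p_t)[h,h]+O(|h|^3).
\]
This includes the case $p_t=0$, in which $M_t\equiv0$. From now on $t\in[\frac14,\frac34]$. By Lemma \ref{L:curvature}, the form $E_t=(1-t)A(p_0)+tA(p_1)-A(p_t)$ is positive definite on $\eta^\perp$. By compactness there are $\delta,\omega>0$ such that $E_t[h,h]\ge6\delta|h|^2$ whenever $|\eta\cdot h|\le\omega|h|$. For such $h$,
\[
\max\{M_0,M_1\}-M_t\ge(1-t)M_0+tM_1-M_t\ge3\delta|h|^2-C|h|^3.
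\]
For all other $h$, the linear terms give $\max\{M_0,M_1\}-M_t\ge\omega|h|/4-C|h|^2$. So, for a small $r_0$,
\begin{equation}\label{gain}
\max\{M_0(h),M_1(h)\}\ge M_t(h)+2\delta|h|^2\qquad\text{for }|h|\le r_0 .
\end{equation}

The matrix $D^2_{xy}c$ is bounded near the pairs $(x_0,y_t)$. Hence, if $r_0$ and $\theta$ are small, then for $|h|=r\le r_0$ and $|y-y_t|\le\theta r$,
\begin{equation}\label{loss}
|c(x_0+h,y)-c(x_0,y)+M_t(h)|\le C\theta r^2\le\delta r^2 .
\end{equation}
By \eqref{ridge}--\eqref{loss}, the values of $u+c(\cdot,y)$ on $\p B_r(x_0)$ exceed its value at $x_0$ by at least $\delta r^2-\kappa>0$. It therefore has a local minimum in $B_r(x_0)$, and Corollary \ref{C:local} applies.

The constants enter only through \eqref{gain} and \eqref{loss}. The last assertion follows since $c$ is invariant under rotations and homogeneous of degree $-s$.
\end{proof}

We shall combine this lemma with an elementary volume bound. If the endpoints of an arc are a distance $\ell$ apart, its $\varrho$-neighbourhood has volume at least $C^{-1}\ell\varrho^{n-1}$. To see this, slice by hyperplanes orthogonal to the chord.

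\begin{proposition}[Contact sets meeting the target are singletons]\label{P:single}
Assume {\bf (H0)}--{\bf (H1)}. If $x_0\in\Omega^+$ and $y_0\in\p^cu(x_0)\cap\Omega^-$, then $\p^cu(x_0)=\{y_0\}$ and $\p^cv(y_0)=\{x_0\}$.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove the first equality. If it fails, the convex set $P_{x_0}(\p^cu(x_0))$ contains a non-trivial segment $[p_0,p_1]$ with $p_0=P_{x_0}(y_0)\ne0$. Shorten the segment so that it misses the origin and $f^-$ is bounded below near the corresponding arc. Then \eqref{ridge} holds with $\kappa=0$. For all small $r$, Lemma \ref{L:ridge}, \eqref{mass} and H\"older's inequality give
\[
C^{-1}r^{n-1}\le\mu^+(B_r(x_0))\le C\|f^+\|_{L^n(B_r(x_0))}\,r^{n-1}.
\]
This is false as $r\to0$.
\end{proof}

\begin{theorem}[Singular points are sent to the boundary or to infinity]\label{T:open}
Assume {\bf (H0)}--{\bf (H1)}, and set
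\[
\Sigma^+=\{x\in\Omega^+\mid\p^cu(x)\cap\Omega^-=\emptyset\},\qquad
\Sigma^-=\{y\in\Omega^-\mid\p^cv(y)\cap\Omega^+=\emptyset\}.
\]
These sets are relatively closed and have measure zero, and $G:\Omega^+\setminus\Sigma^+\to\Omega^-\setminus\Sigma^-$ is a homeomorphism. As $x$ approaches a point of $\Sigma^+$, its image $G(x)$ leaves every compact subset of $\Omega^-$. The regularity assertions of Theorem \ref{T:main}(c) hold on $\Omega^\pm\setminus\Sigma^\pm$, under the corresponding local assumptions on $f^\pm$ in $\Omega^\pm$.
\end{theorem}

\begin{proof}
By Proposition \ref{P:single}, the contact relation restricts to a bijection of $\Omega^+\setminus\Sigma^+$ onto $\Omega^-\setminus\Sigma^-$, and all contact sets of these points are singletons. If $x_j\to x$, then every limit of points of $\p^cu(x_j)$ belongs to $\p^cu(x)$. Since $\Rh$ is compact, this shows that $\Omega^+\setminus\Sigma^+$ is open and that $G$ is continuous there. It also gives the stated behaviour near $\Sigma^+$. The optimal plan is concentrated on contact pairs in $\Omega^+\times\Omega^-$, so $\mu^+(\Sigma^+)=0$, and $\Sigma^+$ is Lebesgue null by {\bf (H1)}. The same arguments apply to $\Sigma^-$ and $G^{-1}$.

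Now fix $x_0\in\Omega^+\setminus\Sigma^+$ and $y_0=G(x_0)$. For $(x,y)$ near $(x_0,y_0)$, the maps $P_y$ and $P_x$ are diffeomorphisms near $x_0$ and $y_0$ respectively, with uniform $C^2$ bounds on them and their inverses. So they send all sufficiently small balls $U\Subset\Omega^+$ and $V\Subset\Omega^-\setminus\Sigma^-$ around these points to strongly convex sets. By continuity of $G^{-1}$, we may shrink $V$ until the open set $U'=G^{-1}(V)$ lies in $U$.

The restriction of $G$ to $U'$ pushes $f^+1_{U'}$ forward to $f^-1_V$. It is the unique optimal map between them, since its graph consists of contact pairs. After normalizing the masses, Lemma \ref{L:curvature} and Theorem \ref{T:known} give the regularity of $G$ near $x_0$. That of $G^{-1}$ follows by symmetry.
\end{proof}

\section{The set sent to infinity}

We now assume {\bf (H0)}--{\bf (H2)}. The points of $K^+$ minimize $u$, so they lie at least as close to $G(x)$ as $x$ does. When $x$ is near the middle of a segment in $K^+$, this is possible only if $G(x)$ is very far away.

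\begin{theorem}[Decay of the target bounds the dimension]\label{T:dimension}
Let $1\le k\le n-1$. If
\[
\liminf_{R\to\infty}R^{n-k}\mu^-(\{|y|\ge R\})=0,
\]
then the convex set $K^+$ has dimension less than $k$.
\end{theorem}

\begin{proof}
Suppose not. The hypothesis is invariant under rigid motions, so we may write $x=(x',x'')\in\R^k\times\R^{n-k}$ and assume $K^+\supset\{|x'|\le2\varrho,\ x''=0\}$. Let
\[
X_\e=\{|x'|\le\varrho,\ |x''|\le\e\},
\]
and take $x\in X_\e$ and a finite $y\in\p^cu(x)$. Each $z\in K^+$ satisfies $u(z)\le u(x)$ and $u(z)+c(z,y)\ge u(x)+c(x,y)$. Hence $|z-y|\le|x-y|$.

Apply this to the two points $z=z_0\pm\varrho e_1$, where $z_0=(x',0)$, and average the squares. This gives
\[
|z_0-y|^2+\varrho^2\le|x-y|^2\le(|z_0-y|+\e)^2 .
\]
So $|y|\ge\varrho^2/(4\e)$ when $\e$ is small. Consequently
\[
\mu^-(\{|y|\ge\varrho^2/(4\e)\})\ge\mu^+(X_\e)\ge C^{-1}\e^{n-k}
\]
for all small $\e$, which contradicts the hypothesis.
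\end{proof}

Next we apply Lemma \ref{L:ridge} to a segment with one endpoint at $p=0$. Write $\lambda(R)$ for the essential infimum of $f^-$ on $B_R$.

\begin{theorem}[Rate of escape]\label{T:rate}
If $f^+$ is bounded, then every $x\notin K^+$ sufficiently close to $K^+$ satisfies
\[
|G(x)|\,\lambda(5|G(x)|)^2\le C\dist(x,K^+).
\]
\end{theorem}

\begin{proof}
Let $\bar x\in K^+$ be nearest to $x$, and put $\e=|x-\bar x|$ and $y=G(x)$. By Theorem \ref{T:main}(a), $|y|$ is large when $\e$ is small. The function $M=-c(\cdot,y)-v(y)$ lies below $u$, and $M(\bar x)\le\min u<u(x)=M(x)$. Choose $x_0$ on the segment $[\bar x,x]$ with $M(x_0)=\min u$, and let $R=|y-x_0|$.

The inequality $u\ge\max\{\min u,M\}$ is then \eqref{ridge}, with $p_0=0$, $p_1=P_{x_0}(y)$ and $\kappa=u(x_0)-\min u$. By Theorem \ref{T:convex}(c) we have $u(x_0)\le u(x)$, so
\[
\kappa\le M(x)-M(x_0)\le2\e R^{-s-1}.
\]
Let $\delta,r_0,\theta$ be the constants of Lemma \ref{L:ridge} for the pair $(0,e_1)$. Since $|p_1|=R^{-s-1}$, the rescaled lemma applies with $r=(3\e R/\delta)^{1/2}$, which is less than $r_0R$ for small $\e$.

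The arc $y_t=x_0+t^{-1/(s+1)}(y-x_0)$, $\frac14\le t\le\frac34$, is a straight segment of length comparable to $R$. For small $\e$, its $\theta r$-neighbourhood lies in $B_{5|y|}$. So \eqref{mass} gives $\lambda(5|y|)Rr^{n-1}\le Cr^n$, that is, $R\,\lambda(5|y|)^2\le C\e$.
\end{proof}

\section{Neither threshold can be improved}\label{S:examples}

\subsection{Jumps for $s>2$}

We adapt Loeper's counterexample \cite{Loeper}. The marginals are made equal by placing the source and the target in two tight clusters.

\begin{proof}[Proof of Theorem \ref{T:sharp}(a)]
By Lemma \ref{L:curvature} there are $\bar p\ne0$ and orthonormal $\xi,\eta$ such that, for all small $\ell>0$, the points $p_\pm=\bar p\pm\ell\eta$ satisfy $0\notin[p_-,p_+]$ and
\[
\Delta:=\big(A(p_+)+A(p_-)-2A(\bar p)\big)[\xi,\xi]<0 .
\]
Set $y_\pm=Y_0(p_\pm)$, $\bar y=Y_0(\bar p)$, and
\[
M_\pm(x)=c(0,y_\pm)-c(x,y_\pm),\qquad w=\max\{M_+,M_-\}.
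\]
The hypersurface $\{M_+=M_-\}$ has normal $\eta$ at the origin, so it contains a curve $x(t)=t\xi+O(t^2)$. On this curve $w=(M_++M_-)/2$, and hence
\[
w(x(t))+c(x(t),\bar y)-c(0,\bar y)=\Delta t^2/4+O(t^3).
\]
Therefore
\begin{equation}\label{notmin}
0\text{ is not a local minimum point of }w+c(\cdot,\bar y).
\end{equation}

\emph{A symmetric optimal plan.} Send normalized Lebesgue measure on $\overline B_\ell$ to $y_+$ where $M_+\ge M_-$, and to $y_-$ elsewhere. Let $\gamma_0$ be the average of this plan and its reflection in the diagonal, and let $\rho_0$ be the common marginal of $\gamma_0$. It has two atoms, whose masses tend to $1/4$ as $\ell\to0$, because $(M_+-M_-)/(2\ell)=\eta\cdot x+O(|x|^2)$.

On $S=\overline B_\ell\cup\{y_\pm\}$ define $\phi=w$ on $\overline B_\ell$ and $\phi(y_\pm)=-c(0,y_\pm)$. Then $\phi(x)+\phi(y)+c(x,y)\ge0$ when $x,y$ lie in different clusters, with equality on $\spt\gamma_0$. Within a cluster, $c\to\infty$ as $\ell\to0$, while $\phi$ stays bounded. Fix $\ell$ so small that the inequality holds on all of $S\times S$ and both atoms have mass less than $1/3$. Then $\gamma_0$ is optimal, and $\rho_0$ satisfies the hypothesis of Lemma \ref{L:potentials} for some $\beta$.

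\emph{Smoothing.} Let $\rho_j$ be the convolution of $\rho_0$ with a Gaussian of variance $1/j$. It satisfies the same hypothesis with the same $\beta$. Let $u_j,v_j,\gamma_j$ be the potentials and the optimal plan for $f^\pm=\rho_j$. Along a subsequence, $u_j\to u$ and $v_j\to v$ locally uniformly, and $\gamma_j$ converges weakly to a plan $\gamma$ with both marginals $\rho_0$. We have $u+v+c\ge0$, with equality on $\spt\gamma$. Hence
\[
\int(u+v+c)\,d\gamma_0=\int c\,d\gamma_0-\int c\,d\gamma\le0 ,
\]
and equality also holds on $\spt\gamma_0$. It follows that $u=w+u(0)$ near the origin, so $\p u(0)=[p_-,p_+]$.

Let $H=\{p\mid(p-\bar p)\cdot\eta=0\}$. We claim that, for some $r>0$ and all large $j$,
\begin{equation}\label{avoid}
P_x(y)\notin H\cup\{0\}\qquad\text{whenever }|x|\le r\text{ and }y\in\p^cu_j(x).
\end{equation}
Otherwise there are offending pairs with $x\to0$ and $j\to\infty$. The $u_j$ are uniformly Lipschitz and semiconvex, so a subsequence of the subgradients $P_x(y)$ converges to a point of $\p u(0)\cap(H\cup\{0\})=\{\bar p\}$. Then $y\to\bar y$, and the origin minimizes $u+c(\cdot,\bar y)$. This contradicts \eqref{notmin}.

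\emph{The jump set.} Fix a large $j$. By \eqref{avoid} and compactness, the optimal map is bounded on $B_r$. Let $F_\pm$ be the set of $x\in B_r$ for which some $y\in\p^cu_j(x)$ satisfies $\pm(P_x(y)-\bar p)\cdot\eta\ge0$. These sets are relatively closed and cover $B_r$.

Let $x_\pm=\pm t\eta$, with $t>0$ small and independent of $j$. The function $u$ is differentiable at $x_\pm$, with gradient close to $p_\pm$. So $x_+\notin F_-$ and $x_-\notin F_+$ for large $j$. Every small translate of the segment $[x_-,x_+]$ is connected and meets both $F_+$ and $F_-$, so it meets $J=F_+\cap F_-$. The projection of $J$ onto $\eta^\perp$ therefore contains a ball, and $J$ has positive $(n-1)$-dimensional measure.

By \eqref{avoid}, $u_j$ has two distinct subgradients at each point of $J$. So $Du_j$ has no essential limit there, and by \eqref{map} neither does the optimal map.
\end{proof}

\subsection{Singular discs for heavy tails}

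Here we construct the potential first and read off the densities. Call a $C^2$ function $u$ \emph{elliptic} at a point if $Du\ne0$ and $D^2u-A(Du)>0$ there. If $G=Y_x(Du)$, differentiating $Du=P_x(G)$ gives $D^2u-A(Du)=-D^2_{xy}c\;DG$. So $G$ is a local diffeomorphism wherever $u$ is elliptic.

\begin{proof}[Proof of Theorem \ref{T:sharp}(b)]
Write $x=(x',x'')\in\R^k\times\R^{n-k}$, and let $K=\{|x'|\le1,\ x''=0\}$, $d=\dist(\cdot,K)$ and $m=s+2$.

\emph{Near $K$.} With $b=1/144$, consider the $C^2$ function
\[
U(x)=|x''|^m(1+b|x'|^2)+(|x'|-1)_+^m(1+b|x''|^2)\qquad\text{on }\overline B_3 .
\]
Each summand has the form $\varphi^m(1+b|z|^2)$, where $z$ is one of the two groups of variables and $\varphi\ge0$ is a convex function of the other. Where $\varphi>0$, the mixed term of its Hessian in a direction $(\xi,\zeta)$ is bounded in absolute value by
\[
12bm\varphi^{m-1}|\p_\xi\varphi|\,|\zeta|\le\tfrac14m^2\varphi^{m-2}(\p_\xi\varphi)^2+b\varphi^m|\zeta|^2 .
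\]
As $m>2$, this Hessian is at least $\frac12\p_\xi^2(\varphi^m)+b\varphi^m|\zeta|^2$. Both choices of $\varphi$ satisfy $\p_\xi^2(\varphi^m)\ge C^{-1}\varphi^m|\xi|^2$. Hence
\begin{equation}\label{U}
D^2U\ge C^{-1}d^mI,\qquad C^{-1}d^{m-1}\le|DU|\le Cd^{m-1},
\end{equation}
where the lower gradient bound follows from convexity, since $|DU|\ge U/d$. Now $A(p)\le|p|^aI$, $(m-1)a=m$ and $a>1$. So $u_1=\e U$ is elliptic on $\overline B_3\setminus K$ for small $\e$.

\emph{Near infinity.} Let $u_2$ be the radial function with $u_2'(r)=R(r)^{-s-1}$ and $u_2(2)=0$, where $R(r)=r+25/r\ge10$. Its map is $x\mapsto-25x/|x|^2$. The tangential and radial eigenvalues of $D^2u_2-A(Du_2)$ are
\[
R^{-s-1}\Big(\frac1r-\frac1R\Big)>0\qquad\text{and}\qquad(s+1)R^{-s-2}(1-R')>0 .
\]
So $u_2$ is elliptic away from the origin.

\emph{Gluing.} Fix $\e$ so small that, in addition, $|Du_1|\le10^{-s-1}$ on $\overline B_3$ and $u_1<u_2$ for $5/2\le|x|\le3$. Note that $u_1>u_2$ on $\overline B_{3/2}$. Let $\chi$ be smooth, with $\chi(t)=t_+$ for $|t|\ge1$ and $\chi''>0$ on $(-1,1)$. For small $\delta$, the regularized maximum
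\[
u=u_2+\delta\chi\big((u_1-u_2)/\delta\big)
\]
equals $u_1$ on $B_{3/2}$ and $u_2$ for $5/2\le|x|\le3$. Extend it by $u_2$ to $\R^n$.

On the annulus $3/2\le|x|\le5/2$, put $\theta=\chi'((u_1-u_2)/\delta)$ and $\eta=Du_1-Du_2$. Then $Du=\theta Du_1+(1-\theta)Du_2$, which is non-zero because $x\cdot Du_1>0$ and $x\cdot Du_2>0$. Moreover,
\[
D^2u-A(Du)=E(x,\theta)+\delta^{-1}\chi''\,\eta\otimes\eta,
\]
where
\[
E(x,\theta)=\theta D^2u_1+(1-\theta)D^2u_2-A\big(\theta Du_1+(1-\theta)Du_2\big)
\]
does not depend on $\delta$. By ellipticity of $u_1$ and $u_2$, the form $E$ is positive definite for $\theta$ near $0$ or $1$. By Lemma \ref{L:curvature}, it is positive definite on $\eta^\perp$ for all $\theta\in[0,1]$. Compactness gives $\Lambda$ such that $E+\Lambda\eta\otimes\eta>0$ everywhere. Since $\chi''$ is bounded below when $\theta$ stays away from $0$ and $1$, the function $u$ is elliptic on $\R^n\setminus K$ for small $\delta$.

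\emph{The map.} Let $G=Y_x(Du)$. On $B_3$ we have $|G(x)-x|\ge10$, so $|G|\ge7$. Outside $B_3$ we have $G(x)=-25x/|x|^2$. By \eqref{U}, $|G|$ is comparable to $1/d$ near $K$. Thus $G:\R^n\setminus K\to\R^n\setminus\{0\}$ is a proper local diffeomorphism, hence a covering. Points near the origin have exactly one preimage, so $G$ is a diffeomorphism.

Let $y\ne0$. As $x\to\infty$ in the direction $-y$,
\[
u(x)+c(x,y)=u(\infty)-|y|\,|x|^{-s-1}+O(|x|^{-s-2}).
\]
So $u+c(\cdot,y)$ attains its minimum, which we call $-v(y)$, at a finite point. That point is critical, and must therefore be $G^{-1}(y)$. The bounded functions $u,v$ satisfy $u+v+c\ge0$, with equality on the graph of $G$. Hence $G$ is optimal between any absolutely continuous probability measure and its image.

Finally, let $f^+$ be a continuous positive probability density which is proportional to $|x|^{-2n}$ for large $|x|$. It has a finite moment of order $n-1$. Its image $f^-$ under $G$ is continuous and positive on $\R^n\setminus\{0\}$. It is constant near the origin, since $|\det DG|=25^n|x|^{-2n}$ outside $B_3$. Thus $K^+=G^{-1}(\infty)=K$, and for large $R$,
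\[
\mu^-(\{|y|\ge R\})\le\mu^+(\{d\le C/R\})\le CR^{k-n}.\qedhere
\]
\end{proof}

\end{document}
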